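\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\Htw}{\mathbf{H}^2}
\newcommand{\len}{\operatorname{length}}

\begin{document}

\title{Honeycombs in $\Htw$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section*{Abstract}
We prove the hyperbolic honeycomb conjecture. For every integer $k\ge7$, the regular $k$-gon with $120^\circ$ angles gives the least average perimeter among
\begin{itemize}
\item tilings of a closed hyperbolic surface by discs of its area, which need not be congruent or convex;
\item partitions of a sufficiently thick closed hyperbolic surface into regions of its area, which need not be connected;
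\item periodic partitions of $\Htw$ into such regions.
\end{itemize}
A balancing argument reduces the problem to an inequality for a single edge, which we prove by hand for all $k$ at once.

\section{Introduction}

\subsection{The honeycomb conjecture in $\Htw$}

In 2001, Hales \cite{H1} proved that regular hexagons divide the Euclidean plane into unit areas with least perimeter, removing the convexity hypothesis of Fejes T\'oth \cite{FT}. On the sphere, Hales \cite{H2} and Engelstein \cite{E} proved the corresponding results for twelve and four equal areas. In the hyperbolic plane there is one candidate for each integer $k\ge7$: the tiling by regular $k$-gons with $120^\circ$ angles. Its tiles have area and perimeter
\begin{equation}\label{AP}
A=\frac{(k-6)\pi}{3},\qquad P=2k\cosh^{-1}\Bigl(\frac{2}{\sqrt3}\cos\frac\pi k\Bigr).
\end{equation}

Cox \cite{Cox} conjectured that these tilings minimize perimeter on closed hyperbolic surfaces. He and \v Se\v sum \cite{Se} proposed to prove this with an analog of Hales's inequality for a single cell, but Carroll, Jacob, Quinn, and Walters \cite{CJQW} found that the proposed inequality fails for large $k$. Hirsch, Li, Petty, and Xue \cite{HLPX} proved that in a tiling by curvilinear polygons of area $A$, \emph{some} tile has perimeter at least $P$. This settles the case of congruent tiles. The honeycomb problem concerns the \emph{average} perimeter, and allows a tile to gain by bulging into its neighbors. To our knowledge it has remained open for every $k\ge 7$. The recent solutions of the hyperbolic double bubble problem \cite{W1} and of the Euclidean and spherical multi-bubble problems \cite{LWXZ,W2} concern at most $n+2$ regions in dimension $n$, and do not address it.

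Our Main Theorem for tilings (Theorem \ref{main_tilings}) shows that the average perimeter is at least $P$, with equality only for the regular tiling. Our Main Theorem for partitions (Theorem \ref{main_partitions}) allows regions of any topology, provided the surface has no short necks. Some such hypothesis is necessary (Remark \ref{necessary}). It follows that the regular tiling is optimal among all periodic partitions of $\Htw$ (Corollary \ref{plane}), and that the $24$ heptagons of the Klein quartic form a least-perimeter partition into $24$ equal areas (Corollary \ref{klein}). The lower bounds hold for every real $k>6$, and hence for every area, although they are attained only for integers.

\medskip
\paragraph{{\bf The proof.}}
Our strategy has a parallel in the work of Corneli et al.\ \cite{C} on double bubbles in $\mathbf S^3$ and $\mathbf H^3$. They need an inequality, built from the isoperimetric profile of a single bubble, on a large family of volumes. They use concavity in two ways: a balancing argument deduces unequal cases from equal ones, and the remaining checks are made only at the corners of a domain.

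Here the family consists of all curvilinear polygons, and the balanced ones are those whose edges are all congruent. To an edge we assign a \emph{share}, which is $\pi/N$ when $N$ copies of the edge close up to a polygon of area $A$; the number $N$ need not be an integer. Concavity of the isoperimetric profile of $\Htw$ shows that the shares around \emph{any} polygon of area $A$ add up to at least $\pi$ (Proposition \ref{balancing}). It remains to bound the sum of the two shares of one edge, seen from its two sides, by an affine function of its length. For long or strongly bent edges, concavity reduces this to a check at one point (Section \ref{long}). For the others it follows from a trigonometric identity (Section \ref{short}). Section \ref{faces} treats small components, and Section \ref{main} sums over the faces. No computer is used.

\subsection{Attributions}
We use three devices from Hales \cite{H1}: transferring weight between the two sides of an edge and summing with Euler's formula, replacing edges by circular arcs before applying the isoperimetric inequality (an idea going back to Steiner), and erasing edges of small components. Hales transfers a truncated multiple of the area of the bulge. Our transfer is determined by the shares, which is what lets one argument cover every $k$.

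\section{Shares of edges in $\Htw$}

Throughout, $k>6$ is real, $A$ and $P$ are given by \eqref{AP}, and
\[
\mu=k/6,\qquad \nu=\sqrt{\mu^2-1},\qquad\text{so that } A=2\pi(\mu-1).
\]
A disc of area $a$ in $\Htw$ has circumference $I(a)=\sqrt{a^2+4\pi a}$. In particular $I(A)=2\pi\nu$. Curves are piecewise $C^1$, and surfaces are connected and oriented.

\subsection{Area and length formulas}

The \emph{signed area} of a finite system of closed curves in $\Htw$ is the integral of its winding number.

\begin{lem}\label{isop}
A system of closed curves with total length $L>0$ and signed area $Z$ satisfies
\[
Z+2\pi\le\sqrt{L^2+4\pi^2}.
\]
Equality holds only for a circle traversed once.
\end{lem}

\begin{proof}
We may assume $Z>0$, and must show that $L\ge I(Z)$. For $j\ge1$, consider the set where the winding number is at least $j$. These sets have total perimeter at most $L$ and total area at least $Z$. By the classical isoperimetric inequality \cite{O}, a set of area $a$ has perimeter at least $I(a)$, with equality only for a disc. Finally, $I$ is increasing and strictly concave with $I(0)=0$, hence strictly subadditive.
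\end{proof}

Let $e$ be an oriented curve in $\Htw$, and let $\bar e$ be its reverse. The \emph{chord} of $e$ is the geodesic segment joining its endpoints. The \emph{bulge} $x(e)$ is the signed area of $e$ followed by its reversed chord. Thus $x(\bar e)=-x(e)$, and a region to the left of $e$ gains $x(e)$ when the chord is replaced by $e$. For $\ell>0$ put
\[
\Psi_\ell(\phi)=\cos^{-1}\Bigl(\frac{\cos\phi}{\cosh(\ell/2)}\Bigr)\in(0,\pi).
\]

\begin{lem}\label{arcs}
For a chord of length $\ell>0$ and any $|\phi|<\pi$, there is an arc with that chord whose length $a$ and bulge $x$ satisfy
\[
x=\sqrt{a^2+4\phi^2}-2\Psi_\ell(\phi).
\]
\end{lem}

\begin{proof}
For $\phi>0$, take the circular arc to the right of the chord with central angle $2\phi$. If its radius is $R$, then $a=2\phi\sinh R$, and its sector has area $2\phi(\cosh R-1)=\sqrt{a^2+4\phi^2}-2\phi$. If $\phi<\pi/2$, the triangle formed by the center and the chord has base angles $\gamma$ with $\cos\phi=\cosh(\ell/2)\sin\gamma$. Its area is therefore $2\Psi_\ell(\phi)-2\phi$. Since $\Psi_\ell(\pi-\phi)=\pi-\Psi_\ell(\phi)$, the same expression is its signed area for $\phi\ge\pi/2$. Subtracting the triangle from the sector gives the formula.

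For $\phi=0$ take the limiting horocyclic arc, and for $\phi<0$ take the arc belonging to $|\phi|$.
\end{proof}

\begin{lem}\label{bulge}
If $e$ has length $s$ and its chord has length $\ell$, then
\[
|x(e)|\le\frac{s^2}{\sqrt{12}}\sqrt{1-\ell^2/s^2}.
\]
\end{lem}

\begin{proof}
Use Fermi coordinates along a geodesic containing the chord, so that the metric is $\cosh^2y\,dz^2+dy^2$. Parametrize $e$ by arclength $\sigma\in[0,s]$, and define $X$ by $X'=z'\cosh y$ and $X(s/2)=0$. Then $X'^2+y'^2=1$. Since $y$ vanishes at both ends,
\[
|x(e)|=\Bigl|\int_e\sinh y\,dz\Bigr|=\Bigl|\int_0^sX'\tanh y\,d\sigma\Bigr|\le\int_0^s|X|\,|y'|\,d\sigma .
\]
Now $|X|\le|\sigma-s/2|$ gives $\int X^2\le s^3/12$. Also $\int|X'|\ge\ell$ gives $\int y'^2\le s-\ell^2/s$. Apply the Cauchy--Schwarz inequality.
\end{proof}

\subsection{Properties of regular polygons}

For $0\le\phi<\pi/(2\mu)$, define $\Lambda(\phi)\ge0$ by
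\[
\cosh\frac{\Lambda(\phi)}2=\frac{\cos\phi}{\cos\mu\phi}.
\]
When $N=\pi/\phi$ is an integer, $\Lambda(\phi)$ is the side of the regular $N$-gon of area $A$. Put
\[
\phi_0=\pi/k,\qquad \ell_0=\Lambda(\phi_0)=P/k,\qquad \ell_1=\Lambda(2\phi_0),
\]
\[
K=\Lambda'(\phi_0),\qquad q=K\phi_0-\ell_0,\qquad B=\pi K=P+kq,\qquad \kappa=\frac K{2\nu}=\frac B{I(A)} .
\]

\begin{prop}\label{regular}
\begin{enumerate}
\item[(a)] $\Lambda$ has an increasing, strictly concave inverse $m:[0,\infty)\to[0,\pi/(2\mu))$. We have $q>0$, and
\[
2\nu\, m(s)\le s,\qquad Km(s)\le s+q .
\]
Equality holds in the last inequality only at $s=\ell_0$.
\item[(b)] $1<\kappa<1.16$ and $q/(\ell_0+q)<0.138$.
\item[(c)] $0.84\,\ell_1>2\ell_0$.
\end{enumerate}
\end{prop}

\begin{proof}
Write $\psi=\mu\phi$. Differentiation gives
\[
\Lambda'(\phi)=\frac{(\mu-1)\sin(\psi+\phi)+(\mu+1)\sin(\psi-\phi)}{\cos\psi\,\sqrt{\sin(\psi+\phi)\sin(\psi-\phi)}}
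=\frac{\nu\,(\rho+\rho^{-1})}{\cos\psi},
\]
where
\[
\rho^2=\frac{\sin(\psi-\phi)}{\psi-\phi}\cdot\frac{\psi+\phi}{\sin(\psi+\phi)} .
\]
As $\phi\to0$, $\rho\to1$. Moreover
\[
\phi\,\frac{d}{d\phi}\ln\rho^2=(\psi-\phi)\cot(\psi-\phi)-(\psi+\phi)\cot(\psi+\phi)>0,
\]
because $z\cot z$ decreases on $(0,\pi)$. So $\Lambda'$ increases strictly from $2\nu$. Since $\Lambda(0)=0$, this proves (a); the last inequality in (a) compares $m$ with its tangent line at $\ell_0$.

At $\phi_0$ we have $\psi=\pi/6$ and $\psi+\phi<\pi/3$, so $1<\rho^2<2\pi/(3\sqrt3)$. Hence
\[
4<3\kappa^2=\rho^2+2+\rho^{-2}<4.0362<3(1.16)^2 .
\]
Also $\ell_0\ge2\nu\phi_0$ gives
\begin{equation}\label{lq}
\ell_0+q=K\phi_0\le\kappa\ell_0 .
\end{equation}
Therefore $q/(\ell_0+q)\le1-1/\kappa<0.138$, which proves (b).

Finally, $\cosh(\ell_1/2)=2\cos2\phi_0=3\cosh^2(\ell_0/2)-2$. Equivalently,
\[
\sinh(\ell_1/4)=\sqrt{3/2}\,\sinh(\ell_0/2).
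\]
We have $\ell_0/2<\frac12\ln3$. The ratio $\sinh(25y/21)/\sinh y$ increases with $y$, and at $y=\frac12\ln3$ it is less than $1.22<\sqrt{3/2}$. Thus $\ell_1/4>\frac{25}{21}\cdot\frac{\ell_0}{2}$, which is (c).
\end{proof}

\subsection{Shares}

\begin{defn}\label{share}
Let $e$ be an oriented curve of length $s$. A real number $\phi\le s/(2\nu)$ is a \emph{share} of $e$ if there is a curve $e^*$ with the same endpoints, of length $a\ge1.68\,\nu\phi$, such that
\begin{equation}\label{shareineq}
\sqrt{a^2+4\phi^2}\le x(e^*)-x(e)+2\mu\phi .
\end{equation}
\end{defn}

Shares may be negative. The two side conditions on $\phi$ will be needed only for regions that are not discs of area $A$.

\begin{lem}\label{shares}
Let $e$ have length $s$ and a chord of length $\ell$.
\begin{enumerate}
\item[(a)] The number $s/(2\nu)$ is a share of $e$.
\item[(b)] If $x(e)\le0$, then $m(\ell)$ is a share of $e$.
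\item[(c)] If $\ell\ge0.84s>0$, $|\phi|<\pi$, and
\begin{equation}\label{closing}
2\mu\phi-2\Psi_\ell(\phi)=x(e),
\end{equation}
then $\min\{\phi,s/(2\nu)\}$ is a share of $e$.
\end{enumerate}
\end{lem}

\begin{proof}
For (a), take $e^*=e$.

For (b), take the constant curve if $\ell=0$. Otherwise take the arc of Lemma \ref{arcs} with $\phi=m(\ell)$. Then $\Psi_\ell(\phi)=\mu\phi$, which gives \eqref{shareineq}, and $2\nu\phi\le\ell\le\min\{a,s\}$.

For (c), we may assume by (a) that $\phi\le s/(2\nu)$. The arc of Lemma \ref{arcs} gives equality in \eqref{shareineq}, and $a\ge\ell\ge1.68\,\nu\phi$.
\end{proof}

If $\pi/\phi$ is an integer, equation \eqref{closing} says that a regular polygon with $\pi/\phi$ sides of length $\ell$ has area $A$ once each side is replaced by a copy of $e$.

\subsection{Balancing}

The next proposition passes from these balanced polygons to arbitrary ones.

\begin{prop}[Balancing]\label{balancing}
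Let $e_1,\dots,e_N$ form a system of closed curves in $\Htw$ with signed area $tA>0$. Let $\phi_i$ be a share of $e_i$, and put $u=\frac1\pi\sum\phi_i$. Then $u\ge\min\{t,1\}$. If $u<1$, then moreover
\begin{equation}\label{gain}
u-t\ge(1-u)\,\frac{0.7u}{1+0.7(\mu-1)u}.
\end{equation}
If $u=t=1$, then the curves $e_i^*$ form a circle traversed once.
\end{prop}

\begin{proof}
Let the curves $e_i^*$ have total length $a$ and signed area $Z$, and put
\[
W=\sqrt{a^2+4\pi^2u^2}-2\pi u\ge0 .
\]
Sum \eqref{shareineq} over $i$ and use the triangle inequality for the vectors $(a_i,2\phi_i)$. This gives
\[
Z\ge tA+\sqrt{a^2+4\pi^2u^2}-2\pi\mu u=W-A(u-t).
\]
On the other hand, Lemma \ref{isop} gives
\[
Z+2\pi\le\sqrt{a^2+4\pi^2}=\sqrt{(W+2\pi)^2-4\pi(1-u)W}\le W+2\pi-\frac{2\pi(1-u)W}{W+2\pi}.
\]
If $u=t=1$, equality holds in Lemma \ref{isop}. If $u<1$, we obtain
\begin{equation}\label{gainW}
A(u-t)\ge\frac{2\pi(1-u)W}{W+2\pi}\ge0,
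\end{equation}
so $u\ge t>0$. Now $a\ge0.84\cdot2\pi\nu u$ and $0.84^2>0.7$. By concavity of the square root,
\[
W\ge2\pi u\bigl(\sqrt{1+0.7\nu^2}-1\bigr)\ge2\pi u\cdot0.7(\mu-1)=0.7Au .
\]
Substituting this in \eqref{gainW} gives \eqref{gain}.
\end{proof}

\section{The edge inequality for long or bent edges}\label{long}

In this section and the next, $e$ has length $s>0$ and a chord of length $\ell$, and is oriented so that $x(e)\ge0$.

\begin{prop}\label{longprop}
If $\ell\le0.84s$ or $s\ge\ell_1$, then $e$ and $\bar e$ have shares $\phi$ and $\bar\phi$ with $K(\phi+\bar\phi)<2(s+q)$.
\end{prop}

\begin{proof}
By Lemma \ref{shares}, we may take $\phi=s/(2\nu)$ and $\bar\phi=m(\ell)$. Then $K\phi=\kappa s$. If $\ell\le0.84s$, Proposition \ref{regular} gives
\[
K(\phi+\bar\phi)\le1.16s+\ell+q\le2s+q .
\]

Suppose that $s\ge\ell_1$. Since $m(\ell)\le m(s)$, it suffices to show that the convex function
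\[
g(s)=(2-\kappa)s+2q-Km(s)
\]
is positive on $[\ell_1,\infty)$. We have $Km(\ell_1)=2K\phi_0=2(\ell_0+q)$. So, by Proposition \ref{regular}(b) and (c),
\[
g(\ell_1)=(2-\kappa)\ell_1-2\ell_0>0 .
\]
By \eqref{lq}, $g(\ell_0)=q-(\kappa-1)\ell_0\le0$. Convexity now shows that $g$ increases on $[\ell_1,\infty)$.
\end{proof}

\section{The edge inequality for short, nearly straight edges}\label{short}

\subsection{Two curved polygons with a common edge}

Fix $\ell>0$ and let $C=\cosh(\ell/2)$. For $\sigma\ge\ell$, put $m=m(\sigma)$ and $\psi=\mu m$. Define $p\in[0,1)$ and angles $0\le\eta\le\delta\le\psi<\pi/2$ by
\[
p^2=1-\frac{\sinh^2(\ell/2)}{\sinh^2(\sigma/2)},\qquad \sin\delta=p\sin\psi,\qquad \sin\eta=\frac{p\sin m}{C}.
\]
Let $X(\sigma)=2(\mu\delta-\eta)$. This function is continuous, and $X(\ell)=0$.

\begin{lem}\label{identity}
The angles $\phi_\pm=m\pm\delta$ lie in $(-\pi,\pi)$ and satisfy
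\[
2\mu\phi_\pm-2\Psi_\ell(\phi_\pm)=\pm X(\sigma).
\]
\end{lem}

\begin{proof}
Let $D=\cosh(\sigma/2)$, so that $D\cos\psi=\cos m$. Then $D^2\sin^2\psi-\sin^2m=D^2-1$, and hence
\[
D^2-C^2=p^2(D^2-1)=D^2\sin^2\delta-C^2\sin^2\eta .
\]
Thus $C\cos\eta=D\cos\delta$. It follows that
\[
C\cos(\psi\pm\eta)=\cos m\cos\delta\mp\sin m\sin\delta=\cos\phi_\pm .
\]
Since $\psi\pm\eta\in[0,\pi)$, this says that $\Psi_\ell(\phi_\pm)=\psi\pm\eta$.
\end{proof}

So an edge with chord $\ell$ and bulge $X(\sigma)$ has two solutions of \eqref{closing}, one for each side, whose sum is $2m(\sigma)$. The next lemma shows that $\sigma$ can be taken smaller than the length of the edge.

\begin{lem}\label{enough}
If $0.84s\le\ell<s\le\ell_1$, then
\[
X(s)>\frac{s^2}{\sqrt{12}}\sqrt{1-\ell^2/s^2}.
\]
\end{lem}

\begin{proof}
Take $\sigma=s$ above, and put
\[
r=\frac{\sin m}{\sin\psi},\qquad \omega=1-r^2,\qquad v=\sinh^2(s/2).
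\]
Concavity of the sine gives $r\ge1/\mu$. Since $\sin\eta=(r/C)\sin\delta$, it also gives $\eta\le(r/C)\delta$. From $\cos m=\cosh(s/2)\cos\psi$ we find $\omega=v\cot^2\psi$. Therefore
\[
X(s)\ge2p\sin\psi\,\Bigl(\frac1r-\frac rC\Bigr)=2p\,\sqrt{\frac{v}{v+\omega}}\;\frac{C-1+\omega}{C\sqrt{1-\omega}} .
\]
The right side increases with $C$, so we may replace $C$ by $C_*=\cosh(0.42s)$. It then increases with $\omega$, because $C_*-1\le v$. The hypothesis $s\le\ell_1$ means $\psi\le\pi/3$, so $v/3\le\omega<1$. Hence
\[
X(s)\ge\sqrt3\,p\;\frac{C_*-1+v/3}{C_*\sqrt{1-v/3}} .
\]
Convexity of $\sinh$ gives $p\ge\sqrt{1-\ell^2/s^2}$. It remains to prove that
\begin{equation}\label{onevar}
\frac{6(C_*-1)+2v}{s^2}>C_*\sqrt{1-v/3}.
\end{equation}

By the Taylor series, $C_*-1\ge0.0882s^2$ and $v\ge s^2/4+s^4/48$. So the left side of \eqref{onevar} exceeds $1.029+s^2/24$. Since $C_*^2\le1+0.84^2v$, the square of the right side is at most
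\[
1+0.38v-0.235v^2<1.08^2 .
\]
If $s^2\ge3/2$, the left side exceeds $1.09$, and we are done. If $s^2\le3/2$, then $v\le0.29s^2$, because $v/s^2$ increases and $\sinh^2\sqrt{3/8}<0.425$. The right side is then at most
\[
1+0.19v\le1+0.056s^2<1.029+s^2/24 .\qedhere
\]
\end{proof}

\subsection{Conclusion}

\begin{thm}[Edge inequality]\label{edge}
For every curve $e$ of length $s>0$, there are shares $\phi$ of $e$ and $\bar\phi$ of $\bar e$ with
\[
K(\phi+\bar\phi)\le2(s+q).
\]
They can be chosen so that the inequality is strict, unless $e$ is a geodesic segment of length $\ell_0$. In that case we take $\phi=\bar\phi=\phi_0$.
\end{thm}

\begin{proof}
By Proposition \ref{longprop}, we may assume that $\ell\ge0.84s$ and $s\le\ell_1$. If $\ell=s$, then $e$ is geodesic. Take $\phi=\bar\phi=m(s)$ and apply Proposition \ref{regular}(a).

If $\ell<s$, Lemmas \ref{bulge} and \ref{enough} give $X(\ell)=0\le x(e)<X(s)$. So $X(\sigma)=x(e)$ for some $\sigma\in[\ell,s)$. By Lemmas \ref{identity} and \ref{shares}(c), there are shares $\phi\le m(\sigma)+\delta$ of $e$ and $\bar\phi\le m(\sigma)-\delta$ of $\bar e$. Then
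\[
K(\phi+\bar\phi)\le2Km(\sigma)<2Km(s)\le2(s+q).\qedhere
\]
\end{proof}

\section{The face inequality}\label{faces}

\subsection{Weights}

Let $M$ be a closed hyperbolic surface of area $nA$. A \emph{net} $\Gamma$ is a finite graph embedded in $M$ whose vertices have degree at least $3$. We allow \emph{closed edges}, which are simple closed curves containing no vertex. Put $q_e=0$ for a closed edge and $q_e=q$ for every other edge.

A \emph{face} $f$ is a component of $M\setminus\Gamma$. Its \emph{sides} are the oriented edges that have $f$ on their left. We write $L(f)$ for their total length, $N(f)$ for the number of them that are not closed edges, and $t(f)A$ for the area of $f$. A share of a side means a share of any of its lifts to $\Htw$.

\begin{lem}\label{weights}
The sides of $\Gamma$ can be given weights $c(e)$ such that, for an edge of length $s$,
\begin{enumerate}
\item[(a)] $c(e)+c(\bar e)=2(s+q_e)$;
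\item[(b)] $c(e)\ge0.84s+q_e$;
\item[(c)] $c(e)\ge K\phi(e)$ for some share $\phi(e)$, unless $e$ is a homotopically nontrivial closed edge.
\end{enumerate}
\end{lem}

\begin{proof}
If $e$ is not a closed edge, take the shares of Theorem \ref{edge}, labeled so that $\phi(e)\ge\phi(\bar e)$. Let $c(e)=\max\{s+q,K\phi(e)\}$, and define $c(\bar e)$ by (a). Then (c) follows from Theorem \ref{edge}, and (b) follows from $K\phi(e)\le\kappa s$.

A null-homotopic closed edge lifts to a curve with chord of length zero. By Lemma \ref{shares}, its two sides have shares $s/(2\nu)$ and $0$. Give them the weights $\kappa s$ and $(2-\kappa)s$. Give both sides of any other closed edge the weight $s$.
\end{proof}

Put $\beta=B-6q=P+(k-6)q$. Define the \emph{excess} of a face by
\[
E(f)=\sum_{e\text{ a side of }f}c(e)-6q\chi(f)-\beta\min\{t(f),1\}.
\]

\begin{lem}\label{euler}
Let $T=\sum_f\min\{t(f),1\}$. Then
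\[
2\len(\Gamma)\ge nP-\beta(n-T)+\sum_fE(f).
\]
\end{lem}

\begin{proof}
Suppose $\Gamma$ has $V$ vertices and $J$ edges that are not closed. Then $3V\le2J=\sum N(f)$ and $V-J+\sum\chi(f)=\chi(M)$. With the Gauss--Bonnet theorem, this gives
\[
\sum_f\bigl(N(f)-6\chi(f)\bigr)\le-6\chi(M)=\frac{3nA}\pi=n(k-6).
\]
By Lemma \ref{weights}(a), the weights add up to $2\len(\Gamma)+q\sum N(f)$. Hence
\[
2\len(\Gamma)\ge\sum_fE(f)+\beta T-qn(k-6),
\]
and $q(k-6)=\beta-P$.
\end{proof}

\subsection{Positivity of the excess}

Call a face \emph{liftable} if all closed curves in it are null-homotopic in $M$. Such a face lifts to a domain in $\Htw$. Its sides lift to a system of closed curves with signed area $t(f)A$, so Proposition \ref{balancing} applies.

\begin{prop}[Large faces]\label{large}
If $f$ is liftable and $t(f)\ge1$, then $E(f)\ge0$.
\end{prop}

\begin{proof}
By Proposition \ref{balancing}, $\sum c(e)\ge K\sum\phi(e)\ge K\pi=6q+\beta$. Also $\chi(f)\le1$.
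\end{proof}

\begin{prop}[Small faces]\label{small}
If $f$ is liftable, $t=t(f)<1$, and every side of $f$ has length at most $\beta t$, then $E(f)>0$.
\end{prop}

\begin{proof}
Let $\epsilon_0=q/(\ell_0+q)<0.138$ and $\epsilon=6q/B=\epsilon_0/\mu$.

\emph{Case 1: $\mu t\ge1/4$.} With $u$ as in Proposition \ref{balancing}, we have $\sum c(e)\ge Bu$. Since $6q+\beta t=B(t+(1-t)\epsilon)$, it suffices to show that
\[
(u-t)(1-\epsilon)>(1-u)\epsilon .
\]
This is clear if $u\ge1$. If $u<1$, then by \eqref{gain} it suffices that
\[
\frac{0.7u}{1+0.7(\mu-1)u}>\frac{\epsilon_0}{\mu-\epsilon_0},
\qquad\text{that is,}\qquad
0.7\mu u>\frac{\epsilon_0}{1-\epsilon_0}.
\]
Since $u\ge t$, the left side of the last inequality is at least $0.175$. The right side is less than $0.161$.

\emph{Case 2: $\mu t<1/4$.} Put $y=\sqrt{\mu t}<1/2$ and $U=B/\mu=6(\ell_0+q)$. Since $I(A)^2=2\pi A(\mu+1)\le4\pi\mu A$, we have
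\[
L(f)\ge\sqrt{4\pi tA}\ge I(A)\sqrt{t/\mu}=\frac{Uy}\kappa\ge0.862\,Uy .
\]
Also $\beta t<Uy^2$ and $q<0.023\,U$. By Lemma \ref{weights}(b),
\begin{equation}\label{tiny}
E(f)\ge\bigl(N(f)-6\chi(f)\bigr)q+U(0.724y-y^2).
\end{equation}
This is positive if $N(f)\ge6$ or $\chi(f)\le0$.

Otherwise $f$ is a disc with $j\le5$ sides. The bound on their lengths gives $0.862\,Uy\le L(f)<jUy^2$, so $y>0.862/j$. Hence $j\ge2$, so that $N(f)=j$, and $0.17<y<0.5$. The concave function $0.724y-y^2$ exceeds $0.094$ at both ends of this interval, while $(6-j)q<0.092\,U$. So \eqref{tiny} is again positive.
\end{proof}

\section{Honeycombs in $\Htw$}\label{main}

A \emph{tiling by discs} is a finite embedded graph whose faces are open discs. A tiling is \emph{regular} if $k$ is an integer and every tile is a regular $k$-gon with $120^\circ$ angles.

\begin{thm}[Least-perimeter tilings]\label{main_tilings}
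Let $k>6$. If a closed hyperbolic surface is tiled by $n$ discs of area $A$, then the edges have total length at least $nP/2$. Equality holds if and only if the tiling is regular.
\end{thm}

\begin{proof}
Remove dangling edges, which shortens the graph, and disregard vertices of degree $2$. The result is a net without closed edges, in which every face is liftable and has $t(f)=1$. The inequality follows from Lemma \ref{euler} and Proposition \ref{large}.

A regular tiling gives equality. Conversely, suppose equality holds, so that every excess is zero. The proof of Proposition \ref{large} shows that $c(e)=K\phi(e)$ for every side, and that the shares around each face add up to $\pi$. By Lemma \ref{weights}(a) and Theorem \ref{edge}, every edge is a geodesic of length $\ell_0$ with both shares equal to $\phi_0$. So each face has exactly $k$ sides. By the last assertion of Proposition \ref{balancing}, its vertices lie in order on a circle. It is therefore a regular $k$-gon of area $A$, and its angles are $120^\circ$.
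\end{proof}

We now allow arbitrary regions. The \emph{perimeter} of a partition into sets of finite perimeter is half the sum of their perimeters. We use the following existence and regularity theorem.

\begin{prop}[Morgan \cite{M}]\label{morgan}
On a closed Riemannian surface, there is a least-perimeter partition into finitely many regions of any prescribed positive areas adding up to the total area. The boundary of any such minimizer consists of finitely many smooth curves of constant curvature, which are closed or meet in threes at $120^\circ$.
\end{prop}

\begin{defn}
A closed hyperbolic surface is \emph{thick} (for the area $A$) if it has area at least $6A$ and satisfies the following condition. Whenever the boundary of a compact subsurface is nonempty and consists of homotopically nontrivial curves, that boundary has length at least $1.4\,I(A)$.
\end{defn}

A surface with systole at least $1.4\,I(A)$ is thick. Indeed, it contains an embedded disc of radius $0.7\,I(A)$, whose area exceeds $\pi\cdot0.49\cdot4\pi A>6A$.

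\begin{thm}[Least-perimeter partitions]\label{main_partitions}
Let $k>6$. Every partition of a thick closed hyperbolic surface $M$ into $n$ regions of area $A$ has perimeter at least $nP/2$. Equality holds if and only if the partition is a regular tiling.
\end{thm}

\begin{proof}
We may assume that the partition is a minimizer. By Proposition \ref{morgan}, its boundary is a trivalent net $\Gamma$, and every face has $t(f)\le1$. For a union $\Gamma'$ of edges of $\Gamma$, let $T(\Gamma')$ be the sum of $\min\{t(f),1\}$ over its faces. Choose $\Gamma'$ to minimize $\len(\Gamma')-\beta T(\Gamma')$, and write $T=T(\Gamma')$. Since $T(\Gamma)=n$,
\begin{equation}\label{erase}
\len(\Gamma)-\len(\Gamma')\ge\beta(n-T).
\end{equation}
If $T<3$, then $\len(\Gamma)>\beta(n-3)\ge\beta n/2>nP/2$, because $n\ge6$. So assume $T\ge3$.

No edge of $\Gamma'$ has the same face on both sides, since erasing it would leave $T$ unchanged. Hence $\Gamma'$ is a net once vertices of degree $2$ are disregarded, and each face is bounded by disjoint simple closed curves. Erasing a side of $f$ lowers $T$ by at most $t(f)$, so every side of $f$ has length at most $\beta t(f)$. By Propositions \ref{large} and \ref{small}, liftable faces have $E(f)\ge0$, with strict inequality if $t(f)<1$.

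Let $f$ be a face that is not liftable. Then $\chi(f)\le0$, and $f$ lies in no embedded disc. So each null-homotopic boundary curve of $f$ bounds a disc outside $f$. We claim that $L(f)\ge1.4\,I(A)$.

If $f$ has a homotopically nontrivial boundary curve, add these discs to $f$ and use thickness. Otherwise these discs make up the complement of $f$. Their total area is at least $2A$, because $T\ge3$. They lift to $\Htw$, so $L(f)\ge I(2A)\ge\sqrt2\,I(A)$. This proves the claim. By Lemma \ref{weights}(b),
\[
\sum c(e)\ge0.84\cdot1.4\,I(A)>\kappa I(A)=B>\beta ,
\]
and so $E(f)>0$.

Now Lemma \ref{euler} for $\Gamma'$, together with \eqref{erase}, gives
\[
2\len(\Gamma)\ge nP+\bigl(\len(\Gamma)-\len(\Gamma')\bigr)+\sum_fE(f)\ge nP .
\]
If equality holds, then $\Gamma'=\Gamma$ and every excess vanishes. So every face is liftable and has $t(f)=1$. It also has $\chi(f)=1$, since otherwise the proof of Proposition \ref{large} gives $E(f)\ge6q$. Thus $\Gamma$ is a tiling by discs of area $A$, and it is regular by Theorem \ref{main_tilings}. Conversely, the edges of a regular tiling have total length $nP/2$.
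\end{proof}

\begin{rem}\label{necessary}
Theorem \ref{main_partitions} is false without some hypothesis on $M$. If a tile of a regular tiling is glued to itself along an edge, then erasing that edge lowers the perimeter and changes no area. The simplest example is a surface of genus $g$ tiled by a single $(12g-6)$-gon.
\end{rem}

Call a partition of $\Htw$ into regions of area $A$ and finite perimeter \emph{periodic} if a cocompact discrete group of isometries permutes its regions. Such a group has a torsion-free, orientation-preserving subgroup $G$ of finite index. No nontrivial element of $G$ preserves a region, since regions have finite positive area. So the regions form $n=\operatorname{area}(\Htw/G)/A$ orbits. The \emph{average perimeter} is the mean perimeter of representatives of these orbits. It is unchanged when $G$ is replaced by a subgroup of finite index.

\begin{cor}[The honeycomb theorem in $\Htw$]\label{plane}
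Every periodic partition of $\Htw$ into regions of area $A$ has average perimeter at least $P$. Equality holds only for the regular tiling.
\end{cor}

\begin{proof}
The group $G$ is residually finite, and has finitely many conjugacy classes of translation length below any given bound. Passing to a normal subgroup of finite index, we may therefore assume that $M=\Htw/G$ is thick. The regions project to $n$ regions of area $A$ in $M$, and projection does not increase perimeter. Theorem \ref{main_partitions} gives the inequality.

In the case of equality, the projected partition is a regular tiling, and no boundary is lost under projection. So the boundaries of the regions in $\Htw$ lie on the edges of the lifted tiling. Each region is then a union of tiles, and hence a single tile.
\end{proof}

\begin{cor}\label{klein}
The tiling of the Klein quartic by $24$ regular heptagons is a least-perimeter partition of that surface into $24$ equal areas.
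\end{cor}

\begin{proof}
Here $k=7$ and $1.4\,I(A)<5.3$. We use two facts from Schmutz \cite{S}. The Klein quartic has systole $3.93\ldots$. A one-holed torus with geodesic boundary of length $b$ contains a closed geodesic whose length $\sigma$ satisfies $\cosh(\sigma/2)\le\cosh(b/6)+\frac12$.

By the first fact, two or more nontrivial curves have total length greater than $7$. The surface has genus $3$, so a single nontrivial curve that bounds a subsurface cuts off a one-holed torus. By both facts, its length is greater than $10$. So the surface is thick, and Theorem \ref{main_partitions} applies.
\end{proof}

\paragraph{Future work.}
When $k$ is not an integer, the bound $P$ is not attained, and we do not know the best periodic partition. We have also not tried to find the weakest thickness hypothesis in Theorem \ref{main_partitions}. It would be interesting to decide exactly which regularly tiled surfaces admit a shorter partition with regions that are not discs.

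\end{document}
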